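\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1 :} \textit{#2}\par\smallskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
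\newcommand{\w}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title{A Tits Alternative for Free Group Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $\mathrm{II}_1$ factor with positive $1$-bounded entropy contains a copy of $L(\F_\infty)$, which can be chosen free from any diffuse subalgebra of smaller entropy. As an application, every non-amenable subfactor of a free group factor contains $L(\F_2)$. So does every $\mathrm{II}_1$ factor generated by a tuple of microstate free entropy dimension larger than one.
\end{abstract}

\maketitle

\section*{Introduction}

Voiculescu's microstate free entropy dimension $\delta_0$ measures how many matricial approximations a tuple of operators has. A free semicircular $d$-tuple has $\delta_0=d$. The inequality $\delta_0>1$ already rules out Cartan subalgebras \cite{V96} and tensor decompositions \cite{Ge}, and this motivated a search for lower bounds. Shlyakhtenko derived such bounds from free stochastic differential equations \cite{Sh09}. Dabrowski \cite{Dab} then obtained $\delta_0=d$ for $R^\omega$-embeddable tuples with Lipschitz conjugate variables, by solving a free stochastic partial differential equation in $M*L(\F_\infty)$.

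The free group factors are now known to be isomorphic \cite{OAI}, so $\delta_0$ depends on the generators. The $1$-bounded entropy of Jung \cite{Jung} and Hayes \cite{H18} does not, and it is infinite for every $\mathrm{II}_1$ factor having generators with $\delta_0>1$. We recall its definition.

\begin{definition}\label{defh}
Let $(x_i)_{i\geq1}$ be self-adjoint contractions generating a tracial von Neumann algebra $(M,\tau)$, such that $(x_i)_{i\in I}$ generates a subalgebra $N$. For a weak$^*$ neighborhood $O$ of the law of $(x_i)_{i\geq 1}$, let $\Gamma_n(O)$ be the set of families of self-adjoint contractive $n\times n$ matrices with law in $O$. For finite $F$, put $d_F(X,Y)^2=\inf_U\sum_{i\in F}\|UX_iU^*-Y_i\|_2^2$, where $U$ is unitary. With $\cov_\eps$ denoting covering numbers, the \textit{$1$-bounded entropy of $N$ in the presence of $M$} is
$$h(N:M)=\sup_{\eps>0,\ F\subset I}\ \inf_O\ \limsup_{n\to\infty}\frac1{n^2}\log\cov_\eps(\Gamma_n(O),d_F),$$
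and $h(M)=h(M:M)$.
\end{definition}

The usual consequences of $h(M)>0$ say that $M$ lacks some structure which free products also lack. Our main result says that positive entropy produces exact free independence inside $M$.

\begin{thmA}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual, and let $N\subset M$ be a diffuse von Neumann subalgebra with $h(N:M)<h(M)$. Then $M$ contains a copy of $L(\F_\infty)$ which is free from $N$. In particular, if $h(M)>0$, then $L(\F_\infty)$ embeds into $M$.
\end{thmA}

Von Neumann's problem for $\mathrm{II}_1$ factors asks whether a non-amenable factor has to contain $L(\F_2)$. Gaboriau and Lyons \cite{GL} gave a positive answer for factors of suitable wreath products. To our knowledge, the answer was unknown even for subfactors of $L(\F_2)$ itself. The solution of the Peterson--Thom conjecture \cite{H22,BeC,BoC} shows that the non-amenable ones have positive entropy. We thus get the following alternative (see Corollary \ref{tits} for subalgebras which are not factors).

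\begin{thmB}
A subfactor of a free group factor is either amenable or contains $L(\F_2)$.
\end{thmB}

Thus, for the order given by embeddability, no $\mathrm{II}_1$ factor lies strictly between the hyperfinite factor and $L(\F_2)$. Our method gives no information on factors with $h(M)\leq0$.

Let us compare this with earlier sources of exact freeness. Popa \cite{P14} finds Haar unitaries free from any separable subalgebra, but they live in an ultrapower. The free transport of Guionnet and Shlyakhtenko \cite{GS} stays in $M$, but it needs analytic conjugate variables close to the semicircular ones. The constructions of \cite{OAI,Sh26} start from elements which are already free, and those of \cite{BDH} concern explicit subalgebras. In Theorem A we are given no derivation and no regularity. The entropy may also be finite and very small, a case which has to be allowed for Theorem B.

The classical model for Theorem A is Sinai's factor theorem \cite{Sin}, extended to all countable groups by Seward \cite{Sew}: a free ergodic action of positive entropy has a Bernoulli factor. That an arbitrarily small entropy yields infinitely many free generators is parallel to Bowen's theorem on Bernoulli shifts of non-amenable groups \cite{Bow}. As in ergodic theory, we improve approximate independence by summable corrections. Our correction comes from filtering. We observe $Y_r=rz+B_r$, where $z\in M$ and $B$ is a free Brownian motion, and solve
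\begin{equation}\label{filter}
dw_r=\frac{dY_r-E_{\FF_r}(z)\,dr}{1+r},\qquad w_0=0,\qquad \FF_r=W^*(N,Y_t:t\leq r).
\end{equation}
Whatever $z$ is, $w_r$ is semicircular and free from $N$. This is a free form of the innovation theorem \cite{FKK}. Related processes occur in stochastic localization \cite{Eld} and, in free probability, in \cite{BCG,DabP}. As in \cite{Dab}, the solution lives in $M*L(\F_\infty)$, and our task is to move it into $M$.

The paper is organized as follows. In Section 1 we show that the solution of \eqref{filter} ends up close to $z$ when no estimator of $z$ does much better than the linear one.

In Section 2 we show that every unitary of a $\mathrm{II}_1$ factor can be approximated by unitaries of finite entropy over a hyperfinite subfactor, with a universal bound. This plays the role of approximation by finite partitions. It uses a quantitative version of the trace preserving flow of \cite{OAI}.

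In Section 3 we use the entropy gap to find elements $z$ to which Section 1 applies. They are small matrix blocks of one element of $M$, and the main point is a central limit theorem for blocks of random microstates.

Section 4 contains the proof of Theorem A and the applications.

\section{A free filtering equation}

Throughout, $M$ is a $\mathrm{II}_1$ factor with separable predual and $\omega$ is a free ultrafilter on $\mathbb N$. We view $\LL=L(\F_\infty)$ as generated by a sequence of free standard semicircular elements. Products and adjoints of tuples are taken componentwise, $\|a\|_2^2=\sum_i\|a_i\|_2^2$, and $\dist$ refers to $\|\cdot\|_2$. We use the following properties of $h$ (see \cite{H18} and the list in \cite[Section 2.2]{HJK}).
\begin{enumerate}
\item[(h1)] $h(N_1:M_1)\leq h(N_2:M_2)$ if $N_1\subset N_2\subset M_2\subset M_1$. Moreover $h(N:M)\leq0$ if $N$ is amenable, and $h(N:M)\geq0$ unless $h(M)=-\infty$.
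\item[(h2)] $h(N_1\vee N_2:M)\leq h(N_1:M)+h(N_2:M)$ if $N_1\cap N_2$ is diffuse.
\item[(h3)] $h(\bigvee_pN_p:M)=\sup_ph(N_p:M)$ for increasing diffuse subalgebras $N_p$.
\end{enumerate}

From now on $R$ denotes an irreducible hyperfinite subfactor of $M$. These exist by \cite{P81}. Writing $R$ as an infinite tensor product of copies of $\Mat_2=M_2(\mathbb C)$, we get a chain of subalgebras $\Mat_K\subset R$, where $K$ is always a power of $2$. If $R\subset N\subset M$, we write $N=\Mat_K\otimes N_{[K]}$. Then $R_{[K]}$ is irreducible in $M_{[K]}$. By irreducibility of $R$, the expectations $E_K=\tr\otimes\mathrm{id}:M\to M_{[K]}$ satisfy $\|E_K(x)-\tau(x)\|_2\to0$ as $K\to\infty$.

Let $V_n$ be the Euclidean space of self-adjoint $n\times n$ matrices with $\langle X,Y\rangle=\tr(XY)$, where $\tr$ is the normalized trace. Any orthonormal basis $(b_\alpha)$ of $V_K$ satisfies
\begin{equation}\label{basis}
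K^{-2}\sum_\alpha b_\alpha cb_\alpha=\tr(c)1,\qquad c\in\Mat_K.
\end{equation}

\subsection{Exact freeness from a bound on estimators}

Let $N\subset P$ be tracial von Neumann algebras, let $z=z^*\in P$, and let $s$ be a standard semicircular element free from $P$.

\medskip
\noindent\textbf{Assumption $F(\gamma,T)$ over $N$ :} \textit{We have $\|z\|_2^2\leq1+\gamma$ and, for $0<r\leq T$,}
$$\dist\big(z,W^*(N,\sqrt r\,z+s)\big)^2\geq\frac1{1+r}-\gamma.$$

A standard semicircular element free from $N$ satisfies this with $\gamma=0$.

\begin{lemma}\label{innov}
For every $\eps>0$ there are $\gamma>0$ and $T<\infty$ with the following property. If some $z\in P$ satisfies $F(\gamma,T)$ over $N$, then $P*\LL$ contains a Haar unitary which is free from $N$ and within $\eps$ of a unitary of $P$.
\end{lemma}

\begin{proof}
Take a free Brownian motion $(B_r)$ in $\LL$, define $Y_r,\FF_r,w_r$ as in \eqref{filter}, and put $\hat z_r=E_{\FF_r}(z)$. Then $w_r\in\FF_r$ and $(1+r)\,dw_r=dB_r+(z-\hat z_r)\,dr$. Let $p$ be a non-commutative polynomial in one variable with coefficients in $N$. Write $Dp$ for its cyclic gradient and $\partial$ for the free difference quotient over $N$. The free Ito formula \cite{BS} gives
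$$\tau(p(w_r))=\tau(p(0))+\int_0^r\frac{\tau\big(Dp(w_t)(z-\hat z_t)\big)}{1+t}\,dt+\frac12\int_0^r\frac{(\tau\otimes\tau)(\partial Dp(w_t))}{(1+t)^2}\,dt.$$
The first integral vanishes, because $Dp(w_t)\in\FF_t$. The remaining equations determine all these moments by induction on the degree, and they are also satisfied by $\int_0^r(1+t)^{-1}dB_t$. Hence $w_T$ is semicircular of variance $T/(1+T)$ and free from $N$.

The bridge $(B_t-\frac trB_r)_{t\leq r}$ is free from $W^*(P,B_r)$ and generates $\FF_r$ together with $W^*(N,Y_r)$. Therefore $\hat z_r=E_{W^*(N,Y_r)}(z)$. For the linear estimator $l_r=Y_r/(1+r)$, the assumption gives
$$\|\hat z_r-l_r\|_2^2=\|z-l_r\|_2^2-\|z-\hat z_r\|_2^2\leq\frac{1+\gamma+r}{(1+r)^2}-\frac1{1+r}+\gamma\leq2\gamma.$$
Since $(1+r)\,dl_r=dY_r-l_r\,dr$, we have $l_T-w_T=\int_0^T(1+r)^{-1}(\hat z_r-l_r)\,dr$. Thus
$$\|z-w_T\|_2\leq\Big(\frac{1+\gamma}{1+T}\Big)^{1/2}+\sqrt{2\gamma}\,\log(1+T).$$
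Choose $T\geq1$ and then $\gamma$ so that this is at most $\eps/3$. If $\varphi$ is the distribution function of $w_T$, the function $e^{2\pi i\varphi}$ is $3$-Lipschitz on $\mathbb R$, hence on self-adjoint elements for $\|\cdot\|_2$. So the Haar unitary $e^{2\pi i\varphi(w_T)}$ is within $\eps$ of $e^{2\pi i\varphi(z)}$.
\end{proof}

\subsection{From one unitary in a corner to an infinite family}

The constant in the next lemma does not depend on $K$.

\begin{lemma}\label{spread}
Let $R\subset N\subset P\subset M$. Suppose that $P_{[K]}*\LL$ contains a Haar unitary $u$ which is free from $N_{[K]}$ and within $\eps$ of a unitary $v\in P_{[K]}$. Then $P*\LL$ contains a sequence $(S_j)$ of free standard semicircular elements, free from $N$, with $\dist(S_j,P)\leq12\eps$ for all $j$.
\end{lemma}

\begin{proof}
Choose a Haar unitary $a$ and a standard semicircular element $s$ in $R_{[K]}$. The algebras $N_{[K]}$, $uN_{[K]}u^*$ and $u^*N_{[K]}u$ are free. Hence the elements
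$$s_j'=(ua^ju^*)(u^*su)(ua^{-j}u^*),\qquad j\geq1,$$
form a free semicircular family, free from $N_{[K]}$. Replacing $u$ by $v$ moves each of them by at most $12\eps$.

Reindex them by pairs $(j,\alpha)$ and put $S_j=K^{-1}\sum_\alpha b_\alpha\otimes s_{j,\alpha}'$. Then $\dist(S_j,P)\leq12\eps$. The family $(S_j)$ is semicircular over $N=\Mat_K\otimes N_{[K]}$, and by \eqref{basis} its covariance is $E_N(S_ixS_j)=\delta_{ij}\tau(x)$. So it is a standard semicircular family free from $N$. The same formula, applied to the generators of $\LL$, identifies $\Mat_K\otimes(P_{[K]}*\LL)$ with $P*\LL$.
\end{proof}

\noindent\emph{General ideas and strategy.} A family $(S_j)$ as above defines an embedding of $N*\LL$ into $P*\LL$. It fixes $N$ and, for small $\eps$, brings any given element close to $P$. We will compose infinitely many such embeddings. Each needs a new element $z$ which cannot be estimated from the previous ones, so the entropy of $M$ must never be exhausted. We therefore take $z$ in $M_{[K]}$ with $K$ large, and modify it so that it costs entropy $O(K^{-2})$.

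\section{Approximation by unitaries of finite entropy}

This section needs no assumption on $h(M)$. Its goal is the following result.

\begin{theorem}\label{quant}
For every $\eps>0$ there is a constant $C(\eps)$, independent of $M$, $R$ and $K$, with the following property. For every $u\in\UU(M_{[K]})$ there is $u'\in\UU(M_{[K]})$ such that
$$\|u-u'\|_2\leq\eps,\qquad h(W^*(R,u'):M)\leq C(\eps)K^{-2}.$$
\end{theorem}

We will write $u$ approximately as a function of fewer and fewer parameters. At each level the number of parameters is about halved and the logarithm of the Lipschitz constant is about doubled. Their product, which bounds the entropy, stays bounded.

\subsection{A trace preserving flow}

Fix integers $k\geq2$ and $\ell\geq1$, and put $L=2\ell(k+1)$. Fix a list $(i_t,\epsilon_t)_{t\leq L}$ in which every element of $\{1,\dots,k+1\}\times\{\pm1\}$ occurs $\ell$ times. For tuples of unitaries $s=(s_i)_{i\leq k+1}$ and $c=(c_{r,t})_{r\leq k-1,\,t\leq L}$, put
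$$w_r(s,c)=c_{r,1}s_{i_1}^{\epsilon_1}\cdots c_{r,L}s_{i_L}^{\epsilon_L},\qquad\w(s,c)=\big(s,w_1(s,c),\dots,w_{k-1}(s,c)\big).$$
Thus $\w(s,c)$ is a $2k$-tuple. A \emph{Haar family} means a family of free Haar unitaries.

The idea in part (ii) below, to move a long word by a flow built from a small cocycle, is taken from \cite{OAI}. We need almost as many words as variables, with explicit bounds, so we give a full proof.

\begin{lemma}\label{flow}
\begin{enumerate}
\item[(i)] We have $\|\w(s,c)-\w(s',c)\|_2\leq2\ell k\|s-s'\|_2$. If $c$ is a Haar family free from $W^*(s,s')$, the constant $2\ell k$ can be replaced by $\sqrt{2\ell k}$.
\item[(ii)] Let $(s,b)$ be a $2k$-tuple such that $(s,b,c)$ is a Haar family free from an algebra $A$. There is a tuple $s'$ in $W^*(s,b,c)$ such that $(s',c)$ is a Haar family free from $A$ and $\|\w(s',c)-(s,b)\|_2\leq3k/\sqrt\ell$.
\end{enumerate}
\end{lemma}

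\begin{proof}
The first bound in (i) follows by telescoping. In the free case, we can remove $c_{r,L},\dots,c_{r,2}$ one after the other from the trace, and get
$$\tau\big(w_r(s,c)^*w_r(s',c)\big)=\prod_i|\tau(s_i^*s_i')|^{2\ell}.$$
Hence $\|w_r(s,c)-w_r(s',c)\|_2^2\leq2\ell\|s-s'\|_2^2$, which proves (i). For (ii), let $\Gamma$ be the free group generated by $(s,c)$, acting by translation on the real space $\ell^2(\Gamma)$.

\step{1}{Small cocycles with prescribed values on the words.}
A cocycle $d:\Gamma\to\ell^2(\Gamma)$ vanishing on $c$ is determined by the vectors $d(s_i)$, which can be chosen freely. We have
$$d(w_r)=\sum_t\epsilon_t\,p_{r,t}\,d(s_{i_t}).$$
Here $p_{r,t}$ is the prefix of $w_r$ ending with $c_{r,t}$ if $\epsilon_t=1$, and with $c_{r,t}s_{i_t}^{-1}$ otherwise. The change of variables from $c$ to $p$ is triangular, so $(s,p)$ is a free basis of $\Gamma$. Let $J$ be the operator $(d(s_i))_i\mapsto(d(w_r))_r$. Let $\Pi_{r,t}$ be the projection onto the span of the reduced words in $(s,p)$ beginning with $p_{r,t}$. Then
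$$(J^*\xi)_i=\sum_{r,\ t:\,i_t=i}\epsilon_t\,p_{r,t}^{-1}(1-\Pi_{r,t})\xi_r+\sum_{r,\ t:\,i_t=i}\epsilon_t\,p_{r,t}^{-1}\Pi_{r,t}\xi_r.$$
The terms of the first sum are supported on words with different first letters $p_{r,t}^{-1}$. Summed over $i$, its squared norm is therefore at least $(L-1)\|\xi\|^2$. By the Cauchy--Schwarz inequality, that of the second sum is at most $2\ell(k-1)\|\xi\|^2$. Since
$$\sqrt{L-1}-\sqrt{2\ell(k-1)}\geq\frac{3\ell}{2\sqrt L}\geq\sqrt{\frac\ell{2k}},$$
$J$ has a right inverse of norm at most $\sqrt{2k/\ell}$. After truncation we obtain cocycles $d_1,\dots,d_{k-1}$, vanishing on $c$ and with finitely supported values, such that
\begin{equation}\label{small}
\sum_{r,i}\|d_r(s_i)\|^2\leq2k^2/\ell
\end{equation}
and $d_r(w_{r'})$ is as close as we wish to $1_{r=r'}\,\delta_1$.

\step{2}{The flow.}
Write $b_rw_r(s,c)^*=e^{iy_r}$, with $y_r$ uniformly distributed on $[-\pi,\pi]$. The $y_r$ are free, and $Y=W^*(A,y)$ is free from $\Gamma$. Put
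$$H(\gamma)=\sum_r\sum_{g\in\Gamma}d_r(\gamma)(g)\,gy_rg^{-1}.$$
By the cocycle identity, there is a derivation $\DD$ of the algebraic free product $\mathbb C\Gamma*Y$ with $\DD|_Y=0$ and $\DD(\gamma)=iH(\gamma)\gamma$.

We claim that $\tau\circ\DD=0$. The algebras $Y_g=gYg^{-1}$ are free. Let $\mathcal Y$ be the algebra they generate. The derivation $\DD$ preserves each space $\mathcal Y\gamma$, and $\tau$ vanishes on it if $\gamma\neq1$. On $Y_\gamma$ we have $\DD=i[H(\gamma),\cdot]$. So on any given element of $\mathcal Y$, $\DD$ is a finite linear combination of derivations which equal $i[gy_rg^{-1},\cdot]$ on one $Y_\gamma$ and vanish on the others. Conjugating one free factor by a unitary of one of the free factors does not change the joint distribution. Each of these derivations is thus annihilated by $\tau$, which proves the claim.

Now solve $\dot s_j(t)=i\pi_t(H(s_j))s_j(t)$ with $s(0)=s$. Here $\pi_t$ is the homomorphism on $\mathbb C\Gamma*Y$ which fixes $c$ and $Y$ and sends $s$ to $s(t)$. This is a polynomial differential equation for $(s(t),s(t)^{-1})$. Its solution stays unitary, so it is global and real analytic. We have $\dot\pi_t=\pi_t\circ\DD$. Hence all derivatives of $\tau(\pi_t(x))$ vanish at $t=0$, and $\pi_t$ preserves the trace. In particular, for $s'=s(1)$, the family $(s',c)$ is a Haar family free from $A$.

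The elements $gy_rg^{-1}$ are orthogonal, of squared norm $\pi^2/3$. So \eqref{small} gives $\|s'-s\|_2^2\leq7k^2/\ell$. The derivative of $e^{-ity_r}w_r(s(t),c)$ has norm $\|H(w_r)-y_r\|_2$, which is arbitrarily small. Thus $w_r(s',c)$ is arbitrarily close to $e^{iy_r}w_r(s,c)=b_r$.
\end{proof}

\subsection{One level of compression}

In the rest of this section, we write $M_j=M_{[2^jK]}$ and $R_j=R_{[2^jK]}$, so that $M_j=\Mat_2\otimes M_{j+1}$. For unitaries $v_1,\dots,v_4$ of a finite von Neumann algebra $A$, put
$$\Xi(v)=\frac12\begin{pmatrix}v_1&0\\0&v_2\end{pmatrix}\begin{pmatrix}1+v_3&1-v_3\\1-v_3&1+v_3\end{pmatrix}\begin{pmatrix}1&0\\0&v_4\end{pmatrix}.$$
This map is $2$-Lipschitz, and it is onto $\UU(\Mat_2\otimes A)$ by the cosine-sine decomposition. Indeed, polar decomposition puts the first column of a unitary in the form $(u_1\cos\vartheta,u_2\sin\vartheta)$, with $u_1,u_2$ unitary. We take $v_1=u_1e^{-i\vartheta}$, $v_2=iu_2e^{-i\vartheta}$, $v_3=e^{2i\vartheta}$, and $v_4$ then adjusts the second column. We also let $\Xi$ act on $(4k+4)$-tuples, four entries at a time.

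A \emph{decoder} with parameters $(k,\ell)$ is a map from $(4k+4)$-tuples to $2k$-tuples of unitaries, of the form
$$\Psi(a')=f\,\w(\Xi(a'),c)\,g^*.$$
Its \emph{coefficients} are the $2k$-tuple of unitaries $f$, the tuple $c$ and the single unitary $g$. Put $\lambda=\sqrt{8\ell k}$ and $\delta=3k/\sqrt\ell$. Every decoder is $\lambda^2$-Lipschitz.

We use Popa's theorem \cite[Theorem 0.1]{P14} in the following form. Since $R_j\subset M_j$ is irreducible, for every separable $A\subset M_j^\omega$ there is a Haar unitary in $R_j^\omega$ which is free from $A$.

\begin{lemma}\label{level}
Let $M_j\subset A\subset M_j^\omega$ with $A$ separable, and let $a\in\UU(A)^{2k}$. There are a separable $A'\subset M_{j+1}^\omega$ with $A\subset\Mat_2\otimes A'$, a tuple $a'\in\UU(A')^{4k+4}$ and a decoder $\Psi$ with coefficients in $R_j^\omega\cap(\Mat_2\otimes A')$, which have the following property.

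For every tracial $Q'$ there is $Q\subset\Mat_2\otimes(A'*Q')$, free from $A$, such that $\Phi(v)=a^*\Psi(a'v)$ is a $\lambda$-Lipschitz map from $\UU(Q')^{4k+4}$ to $\UU(Q)^{2k}$ with $\|\Phi(1)-1\|_2\leq\delta$.
\end{lemma}

\begin{proof}
Choose a Haar family $(f,c,g)$ in $R_j^\omega$, free from $A$, and define $A'$ by $\Mat_2\otimes A'=W^*(A,f,c,g)$. Put $(s,b)=f^*ag$. Since $f$ is a Haar family free from $W^*(A,c,g)$, so is $(s,b)$. Take $s'$ from Lemma \ref{flow}(ii), and choose $a'$ in $W^*(\Mat_2,s')\cap\Mat_2'$ with $\Xi(a')=s'$. Then
$$\Phi(v)=g\,(s,b)^*\,\w(\Xi(a'v),c)\,g^*,$$
and $\|\Phi(1)-1\|_2\leq\delta$.

If $A_1\supset\Mat_2$ and $A_2$ are free subalgebras of $\Mat_2\otimes A'$, then $A_2$ is free from $W^*(A_1,Q')$. This is the associativity relation
$$(A_2*A_1)*_{\Mat_2}(\Mat_2\otimes Q')=A_2*\big(A_1*_{\Mat_2}(\Mat_2\otimes Q')\big).$$
We use it twice. First, $c$ is free from $W^*(A,s',Q')$, so $\Phi$ is $\lambda$-Lipschitz by Lemma \ref{flow}(i). Second, $g$ is free from $A_3=W^*(A,s,b,c,Q')$. Hence $Q=gA_3g^*$ is free from $A$, and it contains the values of $\Phi$.
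\end{proof}

\subsection{Proof of Theorem \ref{quant}}

\step{1}{Choice of parameters.}
We may assume $\eps\leq1$. Put $k_j=2^{j+2}-2$, so that $2k_{j+1}=4k_j+4$. Write $\lambda_j,\delta_j$ for the constants attached to $(k_j,\ell_j)$, and $\Lambda_j=\lambda_0\cdots\lambda_{j-1}$. Inductively, let $\ell_j$ be the least integer with $\Lambda_j\delta_j\leq\eps2^{-j-2}$. Then $\Lambda_{j+1}\leq C_0^{j+1}\Lambda_j^2$ for a constant $C_0>1$ depending only on $\eps$. With $t_j=\Lambda_j^{-1}\sum_{i\geq j}\Lambda_i\delta_i$, we get
\begin{equation}\label{param}
2^{-j}\log\Lambda_j\leq2\log C_0,\qquad\Lambda_jt_j\leq\eps2^{-j-1}.
\end{equation}

A \emph{code of depth $j$} is a pair $(\Theta,a)$ of the following kind. The tuple $a$ is in $\UU(M_j)^{2k_j}$. The map $\Theta$ is the first coordinate of $\Psi_0\circ\dots\circ\Psi_{j-1}$, where $\Psi_i$ is a decoder with parameters $(k_i,\ell_i)$ and coefficients in $R_i$. Thus $\Theta$ is $\Lambda_j^2$-Lipschitz and $\Theta(a)\in\UU(M_0)$. Define
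$$\osc(\Theta,a)=\sup\big\{\|\Theta(av)-\Theta(a)\|_2:v\in\UU(Q)^{2k_j},\ \|v-1\|_2\leq t_j\big\},$$
where $Q$ runs over tracial algebras and the norm is computed in $\Mat_{2^j}\otimes(M_j*Q)$.

\step{2}{Given a code $(\Theta,a)$ and $\beta>0$, there is a deeper code $(\Theta',a')$ with $\osc(\Theta',a')\leq\beta$ and $\|\Theta'(a')-\Theta(a)\|_2\leq\osc(\Theta,a)+\beta$.}
Let $i$ be the depth of $(\Theta,a)$, and choose $j>i$ with $\Lambda_i\Lambda_jt_j<\beta$. Apply Lemma \ref{level} at the levels $i,\dots,j-1$, starting with $A=M_i$. We get a composition $\Psi$ of decoders and a tuple $\tilde a$ in $M_j^\omega$. For $Q$ free from $M_j^\omega$, the map $v\mapsto a^*\Psi(\tilde av)$ is $\Lambda_j/\Lambda_i$-Lipschitz on $\UU(Q)^{2k_j}$. Its value at $1$ is free from $M_i$ and within $t_i$ of $1$. Consequently
\begin{equation}\label{ideal}
\|\Theta\Psi(\tilde a)-\Theta(a)\|_2\leq\osc(\Theta,a),\qquad\|\Theta\Psi(\tilde av)-\Theta\Psi(\tilde a)\|_2<\beta
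\end{equation}
for all such $v$ with $\|v-1\|_2\leq t_j$.

Lift $\tilde a$ and the coefficients to sequences of unitaries. This gives codes $(\Theta_\nu,a_\nu)$ of depth $j$. By \eqref{ideal}, the required bound on $\|\Theta_\nu(a_\nu)-\Theta(a)\|_2$ holds for $\omega$-most $\nu$. Suppose that $\osc(\Theta_\nu,a_\nu)>\beta$ for $\omega$-most $\nu$, with witnesses $v_\nu$ in $Q_\nu$. In $\prod_\omega(M_j*Q_\nu)$, the tuple $(v_\nu)$ is free from $M_j^\omega$. This contradicts the second inequality in \eqref{ideal}.

\step{3}{The limit and its entropy.}
Start with the code of depth $0$ given by $a=(u,1,1,1)$. Its oscillation is at most $t_0\leq\eps/2$. Apply Step 2 repeatedly with $\beta=\eps2^{-p-2}$, $p\geq1$. The values of the resulting codes converge in $\|\cdot\|_2$ to a unitary $u'$ with $\|u-u'\|_2\leq\eps$.

As generators of $W^*(R,u')$ we use the real and imaginary parts of $u'$ and elements of the algebras $\Mat_{K'}\subset R$. Fix a finite set $F$ of them and $\sigma\in(0,1)$. For arbitrarily large $j$ there is a code of depth $j$ with $\|\Theta(a)-u'\|_2<\sigma$. After a small perturbation, its coefficients lie in some $\Mat_{K'}$ containing $\Mat_{2^jK}$ and the elements of $F$ coming from $R$.

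Any sequence of better and better microstates defines an embedding of $M$ into a matrix ultraproduct. After deleting fewer than $K'$ rows and columns and conjugating, $\Mat_{K'}$ is represented by $\Mat_{K'}\otimes1$. The tuple $a$ then lifts to unitaries commuting with $\Mat_{2^jK}\otimes1$. It follows that, for small $O$ and large $n$, every element of $\Gamma_n(O)$ is within $2\sigma$, for $d_F$, of the image of $\UU(\Mat_{n'})^{2k_j}$ under one $\Lambda_j^2$-Lipschitz map, where $n'\leq n/(2^jK)$.

The source of this map lies in a ball of radius $\sqrt{2k_j}$ in a real space of dimension at most $16\cdot2^{-j}n^2/K^2$. The volume bound for covering numbers gives
$$\frac1{n^2}\log\cov_{6\sigma}(\Gamma_n(O),d_F)\leq\frac{16}{2^jK^2}\log\frac{3\sqrt{2k_j}\,\Lambda_j^2}\sigma.$$
Take the infimum over $O$ and let $j\to\infty$. By \eqref{param}, the theorem holds with $C(\eps)=64\log C_0$.\qed

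\subsection{Choice of the hyperfinite subfactor}

\begin{corollary}\label{chooseR}
If $N\subset M$ is diffuse and $\kappa>0$, there is an irreducible hyperfinite subfactor $R_*\subset M$ with $h(N\vee R_*:M)\leq h(N:M)+\kappa$.
\end{corollary}

\begin{proof}
Start with any $R$. Take $a\in N$ and $a_0\in R$ uniformly distributed on $[0,1]$, such that the spectral projections of $a_0$ for dyadic intervals are the diagonal matrix units. Choose $K_1<K_2<\cdots$ with $C(2^{-p})/K_p\leq\kappa2^{-p}$, and put $f_p(t)=\lfloor K_pt\rfloor/K_p$. We construct unitaries $U_p,v_p$ with $U_1=1$ and
$$f_p(U_p^*v_pav_p^*U_p)=f_p(a_0).$$
The unitary $v_1$ exists since $M$ is a factor. Given $U_p$ and $v_p$, there is a unitary $u_p$ commuting with $f_p(a_0)$ such that $u_p^*f_{p+1}(U_p^*v_pav_p^*U_p)u_p=f_{p+1}(a_0)$. It is a diagonal matrix with $K_p$ entries in $\UU(M_{[K_p]})$. Apply Theorem \ref{quant} with $\eps=2^{-p}$ to each entry, and call the result $u_p'$. Put $U_{p+1}=U_pu_p'$ and $v_{p+1}=U_{p+1}u_p^*U_p^*v_p$.

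Then $\|v_{p+1}-v_p\|_2\leq2^{-p}$, so $v_p$ converges to a unitary $v$. Let $Q=W^*(R,u_1',u_2',\dots)$. By (h2) and (h3), $h(Q:M)\leq\kappa$. Since $f_p(v_pav_p^*)\in Q$ for all $p$, we have $vav^*\in Q$. Thus $N\cap v^*Qv$ is diffuse, and (h2) shows that $R_*=v^*Rv$ works.
\end{proof}

\section{Gaussian blocks of random microstates}

The goal of this section is to verify the assumption of Section 1, with a margin $\zeta$ which does not depend on $K$.

\begin{theorem}\label{source}
Let $R\subset N\subset M$ with $h(N:M)<h(M)$, and let $\gamma>0$, $T<\infty$. There is $\zeta>0$ such that, for all large $K$, some $y=y^*\in M_{[K]}$ has the following properties: $\tau(y^4)\leq600$, and every $z=z^*\in M_{[K]}$ with $\|z-y\|_2\leq\zeta$ satisfies $F(\gamma,T)$ over $N_{[K]}$.
\end{theorem}

\subsection{Concentrated ensembles}

An \emph{ensemble} is a sequence of finite sets $\Omega_\nu$ with their uniform measures, together with sizes $n_\nu\to\infty$. We usually omit $\nu$, and all limits in $\nu$ are taken along $\omega$. A sequence of subsets $\Omega'\subset\Omega$ is a \emph{large} subensemble if $|\Omega'|/|\Omega|=e^{-o(n^2)}$. Put
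$$\MM=\prod\nolimits_\omega\big(L^\infty(\Omega)\otimes\Mat_n,\E\circ\tr\big),\qquad\MM_0=\prod\nolimits_\omega\Mat_n.$$
The mean $\E$ induces the conditional expectation of $\MM$ onto $\MM_0$.

For operators on $V_n$, we also write $\tr$ for the normalized trace, and $\|A\|_1=\tr|A|$. The \emph{normalized covariance} of a centered random vector $\xi\in V_n$ is $\rho=n^2\E[\xi\otimes\xi]$, so that $\E\langle\xi,A\xi\rangle=\tr(\rho A)$. Let $\NN(\rho)$ be the centered Gaussian law with this normalized covariance. Thus $\NN(1)$ is the GUE. We write $\|X\|_{L^2}^2=\E\|X\|_2^2$, and $\WW_1,\WW_2$ for the Wasserstein distances on $V_n$.

\begin{definition}
A \emph{test function} on $V_n$ is a function $\langle a,\cdot\rangle$ with $\|a\|_2\leq1$, or $\langle\cdot,A\,\cdot\rangle$ with $\|A\|\leq1$. Let $X:\Omega\to V_n$ be uniformly bounded in operator norm, and let $\xi=X-\E X$. We call $X$ \emph{concentrated} if for every $\delta>0$ there is $\kappa(\delta)>0$ such that, for $\omega$-most $\nu$,
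$$\Prob\big(|F(\xi)-\E F(\xi)|>\delta\big)\leq e^{-\kappa(\delta)n^2}$$
for all test functions $F$. We call $X$ \emph{linearly concentrated} if this holds for the linear ones.
\end{definition}

\begin{lemma}\label{conc}
\begin{enumerate}
\item[(i)] If $X$ is linearly concentrated, its normalized covariance is uniformly integrable: $\lim_{C\to\infty}\lim_\omega\tr(\rho1_{(C,\infty)}(\rho))=0$.
\item[(ii)] Any countable family of bounded random matrices becomes concentrated on some large subensemble.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The projection $\Pi=1_{(C,\infty)}(\rho)$ has rank at most $n^2\tr(\rho)/C$. For large $C$, the unit sphere of its range has a $\frac12$-net with at most $e^{\kappa(\delta)n^2/2}$ points. So $\|\Pi\xi\|_2\leq2\delta$ outside an exponentially small set, and $\lim\tr(\rho\Pi)\leq4\delta^2$. The same argument applies to $n^2\E'[\xi\otimes\xi]$, where $\E'$ is the mean over any large subensemble.

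(ii) Concentration is equivalent to the following property: on every large subensemble, the mean of $F(\xi)$ differs from $\E F(\xi)$ by $o(1)$, uniformly in $F$. One direction is clear. If concentration fails, a diagonal argument gives test functions deviating by a fixed $\delta$, with a fixed sign, on sets of probability $e^{-o(n^2)}$. These sets form a large subensemble. The same equivalence holds for linear concentration. Both properties pass to large subensembles, so by a further diagonal argument it suffices to treat one $X$. Diagonalization also shows that the two suprema used below are attained.

Choose a large $\Omega'$ maximizing $\lim\|\E'X\|_2$, and put $\mu=\E'X$. By Markov's inequality, the part of $\Omega'$ where $\langle X,\mu\rangle\geq\|\mu\|_2^2-1/n$ is large. If $\mu''$ is the mean over a large subensemble of this part, then
$$\|\mu''-\mu\|_2^2\leq\|\mu''\|_2^2-\|\mu\|_2^2+2/n\leq o(1).$$
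So we may assume that $X$ is linearly concentrated on $\Omega$.

Next choose a large $\Omega'$ maximizing $\lim\tr(A^{-1})$, where $A=1+n^2\E'[\xi\otimes\xi]$. The part of $\Omega'$ where $\langle\xi,A^{-2}\xi\rangle\leq\E'\langle\xi,A^{-2}\xi\rangle+1/n$ is large. For a large subensemble of it, put $B=1+n^2\E''[\xi\otimes\xi]$. Since $B\geq1$,
\begin{align*}
\tr\big((A^{-1}-B^{-1})^2\big)&\leq\tr\big((A^{-1}-B^{-1})B(A^{-1}-B^{-1})\big)\\
&=\tr(B^{-1})-\tr(A^{-1})+\tr\big(A^{-2}(B-A)\big)\leq o(1).
\end{align*}
Hence $\|\min(A,C)-\min(B,C)\|_1\to0$ for every $C$. Uniform integrability now gives $\|A-B\|_1\to0$, as required.
\end{proof}

\subsection{An ensemble adapted to the entropy gap}

The next result is in the spirit of the collapse of microstates in \cite{HJNS}. We use Popa's intertwining theorem \cite[Theorem 2.1, Corollary 2.3]{P06} in the following form. If $A,B$ are subalgebras of a tracial algebra and $\inf_{v\in\UU(A)}\|E_B(v)\|_2>0$, there are a projection $e\in A$, a $*$-homomorphism $\vartheta:eAe\to B$ and an element $w=ew\neq0$ with $xw=w\vartheta(x)$ for $x\in eAe$.

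\begin{proposition}\label{model}
Let $R\subset N\subset M$ with $h(N:M)<h(M)$, and let $\theta>0$. There are an ensemble and a trace preserving embedding $M\subset\MM$ such that:
\begin{enumerate}
\item[(i)] $N\subset\MM_0$, and each $\Mat_K\subset R$ is represented by $\Mat_K\otimes1_{n/K}$;
\item[(ii)] some $x=x^*\in M$ with $\|x\|_2=1$ and $\|\E x\|_2^2\leq\theta$ is represented by a concentrated random matrix $X$ with $\|X\|\leq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Definition \ref{defh} with $(x_i)$ dense for $\|\cdot\|_2$ among the self-adjoint contractions of $M$.

\step{1}{Making $N$ deterministic.}
The number $h=h(N:M)$ is finite. There are $F_0$ and $\eps_0,c>0$ such that every $\Gamma_n(O)$ contains, for infinitely many $n$, at least $e^{(h+2c)n^2}$ points which are $\eps_0$-separated for $d_{F_0}$. On the other hand, for small $O$ and large $n$, it is covered by $e^{(h+c)n^2}$ balls of radius $1/\nu$ for $d_{I\cap[1,\nu]}$. One ball contains $e^{cn^2}$ of the separated points. Conjugate each of them so that its coordinates in $I\cap[1,\nu]$ are within $1/\nu$ of the center. Call the resulting set $\Omega_\nu$, letting $O$ shrink and $n$ grow with $\nu$.

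We get an embedding $M\subset\MM$ with $N\subset\MM_0$, and this persists on subensembles. By Lemma \ref{conc} we may assume that every coordinate $X_i$ is concentrated. Separation gives $\sum_{i\in F_0}\|x_i-\E x_i\|_2^2\geq\eps_0^2/4$, so $M\not\subset\MM_0$.

Let $\PP\subset\MM$ be the $*$-algebra of elements having a representative which takes $e^{o(n^2)}$ values. It contains $\MM_0$. Linear concentration and a union bound give
\begin{equation}\label{orth}
x-\E x\perp\PP\qquad\text{for all }x\in M.
\end{equation}

\step{2}{Removing the deterministic corner.}
Put $y_x=(x-\E x)^*(x-\E x)$, and let $p\in\MM_0$ be the infimum of the kernel projections of the $\E y_x$, $x\in M$. It is the largest projection of $\MM_0$ with $Mp\subset\MM_0$. For $u\in\UU(M)$, the projection $upu^*=(up)(up)^*$ has the same two properties, so $p$ commutes with $M$. By Step 1, $q=1-p\neq0$. We claim that
\begin{equation}\label{nointer}
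\inf_{v\in\UU(M)}\|\E(vq)\|_2=0.
\end{equation}
Otherwise Popa's theorem gives $e\in M$, $\vartheta:eMe\to\MM_0$ and $w=eqw\neq0$ with $xw=w\vartheta(x)$. Conjugating in $M$, we may assume $e\in R$.

Split $e$ into $k$ projections $e_i$ of equal trace. Then $w=\sum_ie_iw\vartheta(e_i)$, and all the $e_i,\vartheta(e_i)$ are deterministic if we take $e_i\in R$. So $w$ has a bounded representative in a deterministic subspace of complex dimension at most $(1/k+o(1))n^2$. It is therefore within $1/k$ of a bounded random matrix with $\exp(O(n^2k^{-1}\log k))$ values. Letting $k\to\infty$ slowly, we get $w\in\PP$.

Choose finitely many partial isometries $r_i\in Re$ with $\sum_ir_ir_i^*=1$. For $x\in M$ we have $xw=\sum_ir_iw\vartheta(r_i^*xe)\in\PP$. Thus $(x-\E x)w$ lies in $\PP$. It is also orthogonal to $\PP$ by \eqref{orth}, so it vanishes. Expanding $y_x$ and using \eqref{orth} shows that $y_x-\E y_x\perp\PP$. Hence $\tau(w^*\E(y_x)w)=\tau(w^*y_xw)=0$ for all $x$. This gives $w=pw$, a contradiction, and \eqref{nointer} follows.

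\step{3}{Conclusion.}
Represent $q$ by deterministic projections whose ranks are divisible by larger and larger powers of $2$, and compress all matrices by them. The new embedding preserves the normalized trace, since $M$ is a factor. Concentration is preserved, since $\tau(q)>0$. Any two embeddings of $R$ into $\MM_0$ are unitarily conjugate, so a deterministic conjugation gives (i).

Finally, take a unitary $v$ for which $\|\E v\|_2$ is very small. Its real or its imaginary part has squared norm at least $1/2$. Approximating that part by some $x_i$ and normalizing, we get (ii).
\end{proof}

\subsection{A central limit theorem for blocks}

Put $m=n/K$, so that $V_n=V_K\otimes V_m$. For $b\in V_K$ and $X\in V_n$, put
$$X_b=K\,E_K\big((b\otimes1)X\big)\in V_m.$$
For an orthonormal basis $(b_\alpha)$, we have $X=K^{-1}\sum_\alpha b_\alpha\otimes X_{b_\alpha}$ and $K^{-2}\sum_\alpha X_{b_\alpha}^2=E_K(X^2)$. For an operator $A$ on $V_n$ and a unit vector $b$, let $A_b$ be the compression of $A$ to $b\otimes V_m\simeq V_m$. Let $A^{[K]}=K^{-2}\sum_\alpha A_{b_\alpha}$ be the partial trace. If $\xi$ has normalized covariance $\rho$, then $\xi_b$ has normalized covariance $\rho_b$.

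The next result resembles Sudakov's theorem on typical projections \cite{Sud}. Here, however, the projection depends on boundedly many parameters, while the dimension of its range tends to infinity.

\begin{proposition}\label{clt}
Let $X$ be concentrated with $\|X\|\leq2$. Let $\xi=X-\E X$ have normalized covariance $\rho$, and let $\zeta>0$. For all large $K$ there is $b\in V_K$ such that
$$\lim\|(\E X)_b\|_2\leq2\lim\|\E X\|_2,\qquad\lim\E\tr(X_b^4)\leq600,\qquad\lim\WW_2\big(\xi_b,\NN(\rho^{[K]})\big)\leq\zeta.$$
\end{proposition}

\begin{proof}
We take $b=D^{-1/2}\sum_{i=1}^D\beta_i$, where the $\beta_i$ are independent and uniform on the unit sphere of $V_K$. The word \emph{average} refers to the $\beta_i$, which are kept fixed under $\E$. Put $\xi_i=\xi_{\beta_i}$ and $S=\xi_b$. Fix $\sigma,\delta,\delta_1>0$. By Lemma \ref{conc}(i), there is $C$ such that $\rho'=\min(\rho,C)$ satisfies $\lim\tr(\rho-\rho')<\delta$.

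\step{1}{Noisy observations barely change the first two moments.}
Let $H$ be a tuple of $V_m$-valued functions on $\Omega$. Let $Y$ be obtained by adding to each entry $\sigma/2$ times an independent GUE matrix. The mutual information $I$ of $Y$ and the point of $\Omega$ is at most $2m^2\sigma^{-2}\|H\|_{L^2}^2$. Let $F_Y$ be a test function depending on $Y$. Write $\bar F$ for the mean of $F(\xi)$ over $\Omega$.

The event $|F_Y(\xi)-\bar F_Y|>\delta$ has probability at most $e^{-\kappa(\delta)n^2}$ under the product of the two marginals. By the data processing inequality, its true probability is at most $(I+\log2)/(\kappa(\delta)n^2)$. Since $|F(\xi)|\leq16$,
\begin{equation}\label{info}
\E|F_Y(\xi)-\bar F_Y|\leq\delta+\frac{64\,\|H\|_{L^2}^2}{\kappa(\delta)\sigma^2K^2}+o(1).
\end{equation}

With independent GUE matrices $g',g''$, put
$$Y'=S-\frac{\xi_i}{\sqrt D}+\frac\sigma2g',\qquad Y''=\frac{\xi_i}{\sqrt D}+\frac\sigma2g''.$$
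Let $a_1$ and $a_2$ be the averages of
$$\E\big\|\E[\xi_i\,|\,Y']\big\|_2\qquad\text{and}\qquad\E\big\|m^2\E[\xi_i\otimes\xi_i\,|\,Y',Y'']-\rho_{\beta_i}\big\|_1.$$
They do not depend on $i$. To compute them, we may let $\beta_i$ run through a random orthonormal basis $(b_\alpha)$. This leaves $Y'$ unchanged and gives $K^2$ variables $Y''_\alpha$, which we take with independent noises. For vectors $c_\alpha$ and operators $A_\alpha$ of norm at most one,
$$K^{-2}\sum_\alpha\langle c_\alpha,\xi_{b_\alpha}\rangle\qquad\text{and}\qquad K^{-2}\sum_\alpha\langle\xi_{b_\alpha},A_\alpha\xi_{b_\alpha}\rangle$$
are test functions of $\xi$. Choose $c_\alpha$ as a function of $Y'$, and $A_\alpha$ as a function of $(Y',Y''_\alpha)$, so as to attain the two norms above. Apply \eqref{info} to $Y'$ with $\delta_1$, and to $(Y',(Y''_\alpha)_\alpha)$ with $\delta$. As $\|\xi\|_{L^2}\leq2$, this gives
\begin{equation}\label{a12}
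\lim a_1\leq\delta_1+\frac{256}{\kappa(\delta_1)\sigma^2K^2},\qquad\lim a_2\leq\delta+\frac{256}{\kappa(\delta)\sigma^2}\Big(\frac1{K^2}+\frac1D\Big).
\end{equation}

\step{2}{Interpolation.}
By Lasry--Lions regularization \cite{LL}, every $1$-Lipschitz function on a Euclidean space is uniformly within $2\sigma$ of a smooth $1$-Lipschitz function $f$ with $\|f''\|\leq1/\sigma$. Take independent $G\sim\NN(\rho'^{[K]})$ and $g\sim\NN(1)$, and put
$$U_t=\sqrt t\,S+\sqrt{1-t}\,G+\sigma g,\qquad U_{t,i,s}=U_t-(1-s)\sqrt{t/D}\,\xi_i.$$
By Kantorovich duality, $\WW_1(S,G)\leq6\sigma+\sup_f\E[f(U_1)-f(U_0)]$. Taylor's formula and Gaussian integration by parts give
\begin{align*}
2\frac d{dt}\E f(U_t)={}&\frac1{\sqrt{tD}}\sum_i\E\langle\xi_i,\nabla f(U_{t,i,0})\rangle\\
&+\frac1D\sum_i\int_0^1\E\langle\xi_i,f''(U_{t,i,s})\xi_i\rangle\,ds-\E\tr\big(\rho'^{[K]}f''(U_t)\big).
\end{align*}
All the following bounds hold uniformly in $f$, and then on average. We can realize $U_{t,i,s}$ as $\sqrt t\,(Y'+sY'')$ plus an independent Gaussian matrix. So the first line is at most $a_1\sqrt{D/t}$. For the same reason, the integrand in the second line equals $\E\tr(\rho'_{\beta_i}f''(U_{t,i,s}))$ up to $(a_2+\delta)/\sigma$.

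For $U=U_{t,i,s}$ and for $U=U_t$, integration by parts in $g$ gives
$$\E\tr\big(\rho'_{\beta_i}f''(U)\big)=\sigma^{-1}\E\langle\rho'_{\beta_i}g,\nabla f(U)\rangle.$$
Hence replacing $U_{t,i,s}$ by $U_t$ costs at most $2C/(\sigma^2\sqrt D)$. Finally, the $\rho'_{\beta_i}$ are independent, bounded by $C$ and have average $\rho'^{[K]}$. So $\|D^{-1}\sum_i\rho'_{\beta_i}-\rho'^{[K]}\|_1$ has average at most $C/\sqrt D$. As $\WW_2(\NN(\rho'^{[K]}),\NN(\rho^{[K]}))\leq\sqrt\delta$, the average of $\WW_1(S,\NN(\rho^{[K]}))$ is at most
$$6\sigma+\sqrt\delta+a_1\sqrt D+\frac{a_2+\delta}\sigma+\frac C{\sqrt D}\Big(\frac2{\sigma^2}+\frac1\sigma\Big).$$
Choose $\sigma$, $\delta$, $D$ and $\delta_1$ in this order. By \eqref{a12}, the limit of this quantity is as small as we wish for all large $K$.

\step{3}{Choice of $b$.}
The average of $\|(\E X)_b\|_2^2$ is $\|\E X\|_2^2$. For $\beta$ uniform on the sphere, the fourth moments of its coordinates show that $\tr(X_\beta^4)$ has average at most $3\tr(E_K(X^2)^2)\leq48$. Our $b$ is rotation invariant, and $\|b\|_2^4$ has average at most $3$. So $\E\tr(X_b^4)$ has average at most $144$.

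For fixed $K$ and $D$, these functions of $b$ are equicontinuous in $\nu$, so averages commute with $\lim_\omega$. By Markov's inequality there is one $b$ for which each of the three limits is at most four times its average. For this $b$, the norms of $\xi_b$ and of the Gaussian matrix have fourth moments bounded by an absolute constant. H\"older's inequality then bounds $\WW_2$ by an absolute constant times $\WW_1^{1/3}$.
\end{proof}

\subsection{Two lemmas on Gaussian matrices}

The covariance $\rho^{[K]}$ need not be scalar. We therefore model free noise by a Gaussian matrix with a matching covariance. Results of the following kind go back to \cite{Sh96}; see also \cite{BBH}.

\begin{lemma}\label{noise}
In the setting of Proposition \ref{model}, let $B\in V_m$ be centered Gaussian and independent of $\Omega$, with uniformly bounded normalized covariance. Put $\eta(a)=\E_B[BaB]$. Assume that $\|\eta(a)-\tau(a)\|_{L^2}\to0$ for representatives of all $a\in M_{[K]}$. Then $B$ converges in joint moments to a standard semicircular element free from $M_{[K]}$.
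\end{lemma}

\begin{proof}
Let $C$ bound the covariance. Then $B$ is a conditional expectation of $\sqrt C$ times a GUE matrix, so all moments of $\|B\|$ are bounded. In an eigenbasis $(e_j)$ of the covariance, $\eta(a)=m^{-2}\sum_jt_je_jae_j$ with $0\leq t_j\leq C$. The operators $a\mapsto e_jae_j$ are orthogonal, each of unnormalized Hilbert--Schmidt norm $m$. So $\eta$ has Hilbert--Schmidt norm at most $C$.

Let $p$ be a monomial in $B$ and representatives of elements of $M_{[K]}$. By the Gaussian Poincar\'e inequality, $\operatorname{Var}_B\tr(cp)=O(m^{-2})$, uniformly for $\|c\|_2\leq1$. Hence $\|\eta(p-\E_Bp)\|_{L^2}\to0$. Integration by parts gives
$$\E_B[Bp]=\sum_{p=p_1Bp_2}\E_B[\eta(p_1)p_2]=\sum_{p=p_1Bp_2}\eta(\E_Bp_1)\,\E_Bp_2+o(1).$$
The error tends to zero in $L^1$ and is bounded in operator norm. By induction on the degree, $\E_Bp$ represents an element of $M_{[K]}$, and $\eta$ can be replaced by $\tau$ in this recursion. This is the recursion satisfied by a free standard semicircular element.
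\end{proof}

\begin{lemma}\label{robust}
Let $G\sim\NN(\Sigma)$ and $B\sim\NN(\Sigma_B)$ in $V_m$, with $\Sigma\leq\Sigma_B$ and $0<c\leq\Sigma_B\leq c'$. Let $\Delta$ be a random vector such that $(G,\Delta)$ is independent of $B$, and put $Y=\sqrt r\,(G+\Delta)+B$. For every measurable $f$,
$$\|G-f(Y)\|_{L^2}\geq\Big(\frac{\tr\Sigma}{1+r}\Big)^{1/2}-\Big(\frac{rc'}c\Big)^{1/2}\|\Delta\|_{L^2}.$$
\end{lemma}

\begin{proof}
Let $\Prob$ be the law of $(G,Y)$ and $\Prob_0$ its law when $\Delta=0$. By convexity, the relative entropy of $\Prob$ with respect to $\Prob_0$ is at most $rm^2\|\Delta\|_{L^2}^2/(2c)$. By the chain rule, this also bounds the mean relative entropy of the conditional laws of $G$ given $Y$.

Under $\Prob_0$, that conditional law is Gaussian with normalized covariance
$$\Sigma-r\Sigma(r\Sigma+\Sigma_B)^{-1}\Sigma,$$
which lies between $\Sigma/(1+r)$ and $c'$. Its mean square distance to any point is thus at least $\tr\Sigma/(1+r)$. By Talagrand's inequality \cite{Tal}, the squared $\WW_2$ distance from it to any law is at most $2c'/m^2$ times their relative entropy. So the mean squared distance between the two conditional laws is at most $(rc'/c)\|\Delta\|_{L^2}^2$. The triangle inequality concludes.
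\end{proof}

\subsection{Proof of Theorem \ref{source}}

Let $\theta\in(0,1/3)$, and take $x$, $X$ from Proposition \ref{model}. The normalized covariance $\rho$ of $\xi=X-\E X$ satisfies $1-\theta\leq\lim\tr\rho\leq1$. By Lemma \ref{conc}(i), there is $C_1$ such that
$$\Sigma=(1-\theta)\min(\rho,C_1)\qquad\text{satisfies}\qquad\lim\tr\Sigma\geq1-3\theta.$$

\step{1}{Choice of the noise.}
The operators $1\otimes\Sigma^{[K]}$ are the images of $\Sigma$ under decreasing conditional expectations. So the numbers $q_K=\lim\tr((\Sigma^{[K]})^2)$ decrease to some $q_\infty$. Choose powers of two $K_\nu\to\infty$, dividing $n_\nu$, which grow so slowly that
$$\tr\big((\Sigma^{[K_\nu]})^2\big)\to q_\infty,\qquad\|E_{K_\nu}(X^2)-1\|_{L^2}\to0.$$
For fixed $K$, put $\Sigma'=1\otimes\Sigma^{[K_\nu]}$, acting on $V_m=V_{K_\nu/K}\otimes V_{n/K_\nu}$. Then
\begin{equation}\label{revmart}
\lim\tr\big((\Sigma^{[K]}-\Sigma')^2\big)=q_K-q_\infty.
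\end{equation}

Let $G'\sim\NN(\Sigma')$ and $\eta'(a)=\E[G'aG']$. By \eqref{basis}, $\eta'=E_{K_\nu}\circ\eta'\circ E_{K_\nu}$. Since $\Sigma\leq(1-\theta)\rho$,
$$\eta'(1)\leq(1-\theta)\,\E\,E_{K_\nu}(\xi^2)\leq(1-\theta)\,\E\,E_{K_\nu}(X^2).$$
Put $d=\max(1-\eta'(1),\theta)$. Then $\theta\leq d\leq1$ and $\|\eta'(1)+d-1\|_2\to0$. With an independent GUE matrix $g$, let
$$B=G'+(\tr d)^{-1/2}d^{1/2}gd^{1/2}.$$
Its normalized covariance satisfies $\Sigma'\leq\Sigma_B$ and $\theta^2\leq\Sigma_B\leq C_1+\theta^{-1}$. Moreover
$$\eta(a)=\E_B[BaB]=\eta'(a)+\frac{\tr(da)}{\tr d}\,d$$
depends only on $E_{K_\nu}(a)$, and $\eta(1)\to1$. For $a\in M_{[K]}$ we have $E_{K_\nu}(a)\to\tau(a)$, because $R$ is irreducible. So Lemma \ref{noise} applies to $B$.

\step{2}{The bound on estimators.}
Let $\zeta>0$. For large $K$, take $b$ from Proposition \ref{clt} and put $y=x_b\in M_{[K]}$. Then $\tau(y^4)\leq600$. The law $\NN(\rho^{[K]})$ is the convolution of $\NN(\Sigma^{[K]})$ and $\NN(\rho^{[K]}-\Sigma^{[K]})$. By the Powers--St\o rmer inequality and \eqref{revmart}, for large $K$,
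$$\lim\WW_2\big(\NN(\Sigma^{[K]}),\NN(\Sigma')\big)^2\leq\lim\|\Sigma^{[K]}-\Sigma'\|_1\leq\zeta^2.$$

Let $Z$ represent a self-adjoint $z\in M_{[K]}$ with $\|z-y\|_2\leq\zeta$. On an extension of $\Omega$, we can write
$$Z=\mu+G_1+G_2+\Delta,\qquad\lim\|\mu\|_2\leq2\sqrt\theta,\qquad\lim\|\Delta\|_{L^2}\leq3\zeta.$$
Here $\mu$ is deterministic, while $G_1\sim\NN(\Sigma')$ and $G_2\sim\NN(\rho^{[K]}-\Sigma^{[K]})$ are independent. In particular $\|z\|_2\leq1+2\sqrt\theta+3\zeta$.

Take $B$ independent of all these variables. Let $p$ be a polynomial with coefficients in $N_{[K]}$. Its coefficients are deterministic, so $p(\sqrt r\,Z+B)$ is a function of $\sqrt r\,Z+B$ alone. Apply Lemma \ref{robust} to its self-adjoint part, conditionally on $G_2$. Together with Step 1, this gives, for $r\leq T$,
\begin{align*}
\|z-p(\sqrt r\,z+s)\|_2&=\lim\|Z-p(\sqrt r\,Z+B)\|_{L^2}\\
&\geq\Big(\frac{1-3\theta}{1+r}\Big)^{1/2}-3\zeta\Big(1+\theta^{-1}\sqrt{T(C_1+\theta^{-1})}\Big).
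\end{align*}
Choose $\theta$ small in terms of $\gamma$, and then $\zeta$ small in terms of $\gamma,T,\theta$ and $C_1$. Neither choice involves $K$, and $F(\gamma,T)$ follows.\qed

\section{Applications}

\subsection{Free elements from an entropy gap}

We first combine the three previous sections.

\begin{proposition}\label{onestep}
Let $R\subset N\subset M$ with $h(N:M)<h(M)$, and let $\eps,\kappa>0$. There is $N\subset P\subset M$ with $h(P:M)\leq h(N:M)+\kappa$ such that $P*\LL$ contains a sequence $(S_j)$ of free standard semicircular elements, free from $N$, with $\dist(S_j,P)\leq\eps$ for all $j$.
\end{proposition}

\begin{proof}
Take $\gamma,T$ from Lemma \ref{innov} for $\eps/12$, and then $\zeta$ from Theorem \ref{source}. Put $t=50/\zeta$. Choose $K$ large enough for Theorem \ref{source} and such that $C(\zeta/2t)K^{-2}\leq\kappa$. Let $y$ be the element given by that theorem.

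As $\tau(y^4)\leq600$, the truncation of $y$ to $[-t,t]$ is within $\zeta/2$ of $y$. Write it as $t\operatorname{Re}u$ with $u\in\UU(M_{[K]})$. Theorem \ref{quant} gives $u'$ within $\zeta/2t$ of $u$. By (h2), $P=W^*(N,u')$ satisfies the entropy bound. The element $z=t\operatorname{Re}u'\in P_{[K]}$ is within $\zeta$ of $y$, so it satisfies $F(\gamma,T)$ over $N_{[K]}$. Lemmas \ref{innov} and \ref{spread} conclude.
\end{proof}

Here is a more precise form of Theorem A. The last assertion of Theorem A is the case $N=R$.

\begin{theorem}\label{main}
Let $N\subset M$ be diffuse with $h(N:M)<h(M)$, and let $\kappa>0$. There is a subfactor $Q\simeq L(\F_\infty)$ of $M$, free from $N$, with $h(N\vee Q:M)\leq h(N:M)+\kappa$.
\end{theorem}

\begin{proof}
We may assume $h(N:M)+\kappa<h(M)$. By Corollary \ref{chooseR}, choose $R$ such that $N_0=N\vee R$ satisfies $h(N_0:M)\leq h(N:M)+\kappa/2$. We construct algebras $N_0\subset N_1\subset\dots\subset M$ and Haar unitaries $u_p\in N_p*\LL\subset M*\LL$, all free from $N_0$. Start with any Haar unitary $u_0\in\LL$.

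Given $N_p$ and $u_p$, approximate $u_p$ within $2^{-p-1}$ by a polynomial $f$ in the generators of $\LL$, with coefficients in $N_p$. Choose $\eps$ such that moving each argument by $\eps$, within the operator norm ball of radius $2$, moves $f$ by at most $2^{-p-1}$. Proposition \ref{onestep} gives $N_{p+1}$ with
$$h(N_{p+1}:M)\leq h(N_p:M)+\kappa2^{-p-2},$$
and a family $(S_j)$ within $\eps$ of $N_{p+1}$. All these entropies stay below $h(M)$, so the induction can continue. Let $\pi_p:N_p*\LL\to N_{p+1}*\LL$ be the trace preserving embedding which fixes $N_p$ and sends the generators of $\LL$ to the $S_j$. Put $u_{p+1}=\pi_p(u_p)$. It is again a Haar unitary free from $N_0$.

Replacing each $S_j$ by $E_{N_{p+1}}(S_j)$ in $f$ shows that $\dist(u_{p+1},N_{p+1})\leq2^{-p}$. Since $\pi_p$ is isometric for $\|\cdot\|_2$ and fixes $N_p$, we also have
$$\|u_{p+1}-u_p\|_2\leq2\dist(u_p,N_p).$$
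So $(u_p)$ converges to a Haar unitary $u$ which is free from $N_0$ and belongs to $\bigvee_pN_p\subset M$.

For a Haar unitary $a\in R$, the elements $u^jau^{-j}$, $j\geq1$, generate a copy $Q$ of $L(\F_\infty)$ free from $N_0$. The entropy bound follows from (h3).
\end{proof}

\subsection{Subalgebras of free group factors}

We use the following form of the solution of the Peterson--Thom conjecture, due to Hayes \cite{H22} together with Belinschi--Capitaine \cite{BeC} and Bordenave--Collins \cite{BoC}. Every non-amenable von Neumann subalgebra $Q$ of an interpolated free group factor $L(\F_t)$, $1<t\leq\infty$, satisfies $h(Q:L(\F_t))>0$ (see \cite[Sections 2.3 and 3]{HJK}).

\begin{corollary}\label{tits}
Let $Q\subset L(\F_t)$ be a von Neumann subalgebra with no amenable direct summand. Then $L(\F_\infty)$ embeds unitally into $Q$. If $Q$ is a factor, the copy can be chosen free from any given amenable subalgebra of $Q$.
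\end{corollary}

\begin{proof}
Suppose first that $Q$ is a factor. By (h1), $h(Q)\geq h(Q:L(\F_t))>0$. An amenable subalgebra of $Q$ is contained in a diffuse amenable one $N$, obtained by tensoring each finite-dimensional summand with a diffuse abelian algebra. Since $h(N:Q)\leq0$, Theorem \ref{main} applies.

In general, solidity \cite{Oz} shows that the center of $Q$ is atomic. For each minimal central projection $e$, the algebra $Qe$ is a non-amenable subfactor of the interpolated free group factor $eL(\F_t)e$. We take the direct sum of the embeddings given by the first case.
\end{proof}

This proves Theorem B. In particular, any two non-amenable subfactors of free group factors embed into each other. For $Q=L(\F_n)$, the last assertion of the corollary is the weak free complementation property conjectured by Popa (see \cite{BDH}).

\subsection{Free entropy dimension}

When the entropy is infinite, free products exhaust the whole factor.

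\begin{corollary}\label{union}
Suppose $h(M)=\infty$. This holds for instance if $M=W^*(X_1,\dots,X_d)$ with $\delta_0(X_1,\dots,X_d)>1$. Then $M$ is generated by an increasing sequence of irreducible subfactors $N_p$ with $N_p\subset N_p*L(\F_\infty)\subset N_{p+1}$.
\end{corollary}

\begin{proof}
The assertion about $\delta_0$ is due to Jung \cite{Jung}; see \cite[Section 2.2]{HJK}. Let $(v_p)_{p\geq1}$ be dense in $\UU(M)$, and put $N_1=R$. Suppose $h(N_p:M)<\infty$. Theorem \ref{main} gives a copy $Q_p$ of $L(\F_\infty)$, free from $N_p$, with $h(N_p\vee Q_p:M)<\infty$. Theorem \ref{quant} with $K=1$ gives $v_p'$ within $1/p$ of $v_p$. By (h2), $N_{p+1}=W^*(N_p,Q_p,v_p')$ again has finite entropy in the presence of $M$.
\end{proof}

This applies to all $R^\omega$-embeddable $d$-tuples, $d\geq2$, with Lipschitz conjugate variables. They generate factors by \cite{DabG} and have $\delta_0=d$ by \cite{Dab}. By \cite{MS,Sni}, they include $q$-Gaussian $d$-tuples for every $-1<q<1$.

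\subsection{Intermediate subalgebras of free products}

\begin{corollary}
Let $P$ be a $\mathrm{II}_1$ factor with $h(P)=0$ and let $Q$ be an $R^\omega$-embeddable tracial von Neumann algebra, both with separable predual. Every von Neumann algebra $M$ with $P\subsetneq M\subset P*Q$ contains a copy of $L(\F_\infty)$ free from $P$.
\end{corollary}

\begin{proof}
Since $P$ is irreducible in $P*Q$, the algebra $M$ is a factor. By \cite[Theorem A]{HJNS}, $P$ is maximal among the subalgebras of zero entropy in the presence of $P*Q$. Thus $h(M)\geq h(M:P*Q)>0\geq h(P:M)$, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}
Positive entropy is not necessary for containing $L(\F_2)$, as the factor $L(\F_2)\overline\otimes L(\F_2)$ shows. Also, Theorem \ref{main} produces a free product inside $M$. It does not assert that $N$ has a free complement generating $M$.
\end{remark}

\end{document}
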